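\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,top=2cm,right=3cm,bottom=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ev}{ev}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sL}{\mathsf{L}}

\begin{document}
\title{On the growth of torsion for modular forms of weight one}
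\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\equiv 23 \pmod{24}$ be prime. The cusp forms of weight one, level $p$ and quadratic character that exist in positive characteristic but do not lift are measured by a finite group $\cT$, the torsion in a coherent cohomology group. We prove that $\log|\cT|+\mu_\infty$ is asymptotic to $\frac1{288}\,p\log p$. Here $\mu_\infty\geq0$ is the contribution of nonholomorphic Maass forms whose eigenvalues are superpolynomially close to $1/4$. Thus $|\cT|\leq p^{(1/288+o(1))p}$, and unless such Maass forms exist the torsion grows at exactly this superexponential rate. We deduce a bound, summed over all characteristics $\ell$, for the number of two-dimensional mod $\ell$ Galois representations of conductor $p$ and quadratic determinant that are unramified at $\ell$ and have large image.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
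\tableofcontents
\setlength{\parskip}{2mm}

\section{Introduction}
For a representation $\rho$ of $\SL_2(\ZZ)$ with finite image, the Riemann--Roch theorem determines the weights of the generators of the module of vector valued cusp forms up to one unknown, the dimension in weight one. Franc and Mason \cite{FM} name this unknown as a motivation for their study of weight profiles. Their test case is the pair of constituents of the representation $\rho$ induced from the quadratic character $\varepsilon$ of $\Gamma_0(p)$, for a prime $p\equiv3\pmod 4$. In characteristic zero the unknown is small, by the work of Duke \cite{Duke} and of Michel and Venkatesh \cite{MV}.

Over the integers there is more to find. Mestre \cite{Ed2} and Buzzard \cite{Buzzard} discovered forms of weight one modulo primes $\ell$ that do not lift to characteristic zero, so that the weight profile changes on reduction. For a given level this happens at finitely many $\ell$ (cf.\ \cite{Khare}), and it is measured by the torsion subgroup $\cT$ of a coherent cohomology group. This torsion carries Galois representations that are unramified at $\ell$, and it is a basic example in the modularity lifting theory of Calegari and Geraghty \cite{CG}. Calegari \cite{Calegari} has produced torsion classes by raising the level, and the computations of Schaeffer \cite{Schaeffer} suggest that the torsion grows at least exponentially with the level. We know of no earlier determination of a rate of growth.

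This paper treats the representation $\rho$ above when $p\equiv23\pmod{24}$. Write the eigenvalues of the Maass cusp forms of weight one, level $p$ and character $\varepsilon$ as $\frac14+t_j^2$, where $0\leq t_1\leq t_2\leq\cdots$ are listed with multiplicity. The holomorphic forms are those with $t_j=0$. Put
\begin{equation}\label{eq:mu}
\mu_\infty=\sum_{0<t_j<\delta_p}\log\frac1{t_j},\qquad \delta_p=\exp\bigl(-(\log p)^{3/2}\bigr).
\end{equation}
Our main result (Theorem \ref{t:main}) is the unconditional formula
\begin{equation}\label{eq:main}
\log|\cT|+\mu_\infty=\Bigl(\frac1{288}+o(1)\Bigr)p\log p.
\end{equation}

The mean spacing of the $t_j$ is of order $1/p$, so one expects the sum (\ref{eq:mu}) to be empty for all large $p$. Whenever it is empty, $|\cT|=p^{(1/288+o(1))p}$. This is faster than exponential in the area of the modular curve. By contrast, for arithmetic hyperbolic $3$-manifolds, which are the usual analogue of weight one, Bergeron and Venkatesh \cite{BV} predict torsion that is exponential in the volume.

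We have not been able to prove that $\mu_\infty$ is negligible, and so we do not obtain an unconditional lower bound for $|\cT|$ alone. Small eigenvalues cause the same difficulty for $3$-manifolds \cite{BV}, \cite{CV}. What follows unconditionally from (\ref{eq:main}) is an upper bound for the torsion and for the number of Galois representations that it supports (Corollary \ref{c:galois}), a lower bound for the nonzero $t_j$, and the fact that for \emph{every} large $p\equiv23\pmod{24}$ either $|\cT|\geq p^{p/289}$ or some nonzero $t_j$ is smaller than $\exp(-c\log^2p)$ (Corollary \ref{c:dichotomy}).

Section \ref{s:integral} defines $\cT$ and expresses its order through three determinants formed from cusp forms of weights $13$ and $14$. Section \ref{s:weight} computes one of them by moving continuously between these two weights, and Section \ref{s:lowering} compares the other two with the Laplace spectrum. Section \ref{s:growth} combines these results with the asymptotic formula of Jorgenson and Kramer \cite{JK} for the Faltings height of $J_0(p)$.

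That torsion, heights and determinants of Laplacians should be related is the content of the arithmetic Riemann--Roch theorem; see \cite{Faltings}, and \cite{Freixas} for modular curves. We claim no novelty for that principle. We use in its place a direct argument whose errors are uniform in $p$. Deformation of the weight by powers of $\eta$ is studied in \cite{Bruggeman}, and differentiating a Gram determinant by means of the Bergman kernel is a standard device, used for example in \cite{BB}.

The following notation is used throughout. The letter $p$ denotes a large prime with $d=p+1=24m$, and implied constants are absolute. Let $\Gamma=\Gamma_0(p)$ and $X=\Gamma\backslash\HH$, with coordinate $\tau=x+iy$, measure $dx\,dy/y^2$, and $q=e^{2\pi i\tau}$. A form of integer weight $k$ has character $\varepsilon^k$, and $M_k$ and $S_k$ are the spaces of holomorphic forms and cusp forms. Put $N=\dim S_1$. For a form $f$ of weight $k$, not necessarily holomorphic, write
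\[
\nu(f)=y^k|f|^2,\qquad \|f\|^2=\int_X\nu(f),\qquad f^*(\tau)=(-i\sqrt p\,\tau)^{-k}f(-1/p\tau).
\]
The map $f\mapsto f^*$ is a multiplicative isometric involution. Let $Y(\tau)\geq\sqrt3/2$ be the largest imaginary part in the $\SL_2(\ZZ)$-orbit of $\tau$. The subset $\{Y>1\}$ of $X$ is a disjoint union of two cylinders $\{y>1\}/w\ZZ$, of widths $w=1$ and $w=p$, and in these coordinates $Y=y$. The covolume of a lattice is the square root of its Gram determinant.

\section{Weight one forms over the integers}\label{s:integral}
The group $\Gamma$ has no elliptic points, the curve $X_0(p)$ has genus $2m$, and a nonzero element of $M_k$ has $2mk$ zeros on it. By Riemann--Roch, $\dim M_1=N+1$ and $\dim S_{13}=d-1$. The congruence condition on $p$ supplies the form
\[
E=\eta(\tau)\eta(p\tau)=q^m+\cdots\in S_1,
\]
which satisfies $E^*=E$ and has no zeros in $\HH$. Let $\Lambda=S_2\cap\ZZ[[q]]$. On $S_2$ the involution $*$ agrees with $U_p$, so it preserves $\Lambda$.

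\begin{dfn}
If $f$ is a meromorphic form of weight one with order at least $1-m$ at both cusps, let $\pi(f)\in\CC^{2m}$ be the list of coefficients of $q^{1-m},\ldots,q^0$ in $f$ and in $f^*$. Let $\cT$ be the torsion subgroup of $\ZZ^{2m}/\pi(E^{-1}\Lambda)$.
\end{dfn}

Let $\cX$ be the Deligne--Rapoport model of $X_0(p)$ over $\ZZ$, let $\Omega$ be its dualizing sheaf, and put $\cL=\Omega(-m[0]-m[\infty])$.

\begin{prop}\label{p:katz}
The group $\cT$ is the torsion subgroup of $H^1(\cX,\cL)$, and for every prime $\ell$,
\[
\dim H^0(\cX_{\FF_\ell},\cL)=N+\dim_{\FF_\ell}\cT/\ell\cT.
\]
If $\ell\nmid 6p$, then $H^0(\cX_{\FF_\ell},\cL)$ is isomorphic to the space $S_1(\FF_\ell)$ of Katz cusp forms of weight one, level $p$ and character $\varepsilon$.
\end{prop}
\begin{proof}
One has $H^0(\cX,\Omega)=\Lambda$ and $H^1(\cX,\Omega)\cong\ZZ$. The cusps are disjoint sections in the smooth locus, exchanged by the Fricke involution, and $q$ is a formal parameter along $\infty$ (see Chapter II of \cite{Mazur}). Division by $E$ acts unipotently on the first $m$ coefficients of a cusp form. The inclusion $\cL\subset\Omega$ therefore gives an exact sequence
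\[
0\to\ZZ^{2m}/\pi(E^{-1}\Lambda)\to H^1(\cX,\cL)\to\ZZ\to0.
\]
This proves the first claim. The second follows from the cohomology sequence for multiplication by $\ell$ on $\cL$. If $\ell\nmid6p$, then the sections of $\Omega$ modulo $\ell$ are the Katz cusp forms of weight two, and $E$ vanishes modulo $\ell$ only at the cusps because $E^{24}=\Delta(\tau)\Delta(p\tau)$. Division by $E$ gives the last claim.
\end{proof}

\begin{rmk}
In odd weights other than one, the dimensions of the spaces of cusp forms do not depend on the characteristic $\ell\nmid 6p$. Hence the cuspidal weight profile of $\rho$ modulo such a prime differs from the profile in characteristic zero exactly when $\ell$ divides $|\cT|$.
\end{rmk}

The conditions that cut out $S_1$ from $S_2$ are concentrated at the cusps. We will exchange them for conditions that are spread evenly over $X$. Let $G=\Delta\cdot(j-1)$, a form of weight $12$ and level one with constant term $1$. Its zeros form a set $Z\subset X$ of $d$ points, and they are simple. Let $W_k$ be the sum of the fibres at $Z$ of the bundle of forms of weight $k$, with squared norm $\sum_{z\in Z}\nu$. Write $\ev$ for restriction to $Z$.

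Let $M_1(\ZZ)$ be the set of $h\in M_1$ with $h,h^*\in\ZZ[[q]]$, and let $S_1(\ZZ)=S_1\cap M_1(\ZZ)$. Since $*$ preserves $\Lambda$, we have $S_1(\ZZ)=S_1\cap\ZZ[[q]]$, and this is the kernel of $\pi$ on $E^{-1}\Lambda$. The coefficients of $q^0,\ldots,q^{m-1}$ in $h$ and $h^*$ embed $M_1(\ZZ)/\ZZ E$ in $\ZZ^{2m}$, for if they all vanish then $h/E$ is constant.

\begin{lem}\label{l:lattices}
The logarithm of each of the following is $O(N\log p)$:
\begin{enumerate}
\item[(a)] the covolume of $S_1(\ZZ)$ for the norm $\|h\|$,
\item[(b)] the covolume of $M_1(\ZZ)$ for the norm $\|\ev h\|$,
\item[(c)] the index of $M_1(\ZZ)/\ZZ E$ in its saturation in $\ZZ^{2m}$.
\end{enumerate}
\end{lem}
\begin{proof}
The space $S_1$ has a Galois stable basis of newforms $f$. By \cite{DS}, the coefficient $a_n(f)$ is an algebraic integer bounded by the number of divisors of $n$. Moreover $f^*$ is a newform times a scalar of modulus one. The forms $\sum_fa_r(f)f$, for $1\leq r\leq 2m$, lie in $S_1(\ZZ)$. They span $S_1$, because an element of $S_1$ is determined by its first $2m$ coefficients. Together with $\theta=\theta^*=\sum_{a,b}q^{a^2+ab+6mb^2}$ they span $M_1$. At both cusps their $n$th coefficients are $O(p^2(n+1))$, so their lengths are at most $p^{O(1)}$ in (a), in (b) and in $\ZZ^{2m}$. Hadamard's inequality gives the upper bounds in (a) and (b). It also gives (c), since a sublattice of $\ZZ^{2m}$ has covolume at least one.

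Now let $0\neq h\in M_1(\ZZ)$. The function $u=p^6h^{12}/\Delta$ has integer coefficients, and so does $u(-1/\tau)=h^*(\tau/p)^{12}/\Delta(\tau)$. Thus its characteristic polynomial over $\CC(j)$ has coefficients in $\ZZ[j]$, and the values of $u$ on $Z$ are the roots of a monic polynomial over $\ZZ$. They are not all zero, as $h$ has only $2m<d$ zeros. So one of them has modulus at least one. Since $\nu(\Delta)$ is constant on $Z$, it follows that $\|\ev h\|^2\gg1/p$. For cusp forms the mean value inequality gives $\|h\|\gg\|\ev h\|$. The Gram matrices in (a) and (b) are real, because $\tau\mapsto-\bar\tau$ preserves $X$ and $Z$. Minkowski's theorem now gives the lower bounds.
\end{proof}

A \emph{volume} on a vector space is a norm on its top exterior power. A Hermitian norm defines a volume, and so does the $\ZZ$-span of a basis. Suppose that
\[
0\to K\to V\xrightarrow{\phi}W\to Q\to0
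\]
is an exact sequence of spaces with volumes. Choose a basis $\mathbf a$ of $K$, extend it by $\mathbf b$ to a basis of $V$, and extend $\phi\mathbf b$ by $\mathbf c$ to a basis of $W$. The \emph{determinant} of the sequence is
\[
\Xi=\frac{|\mathbf a|_K\,|\phi\mathbf b\wedge\mathbf c|_W}{|\mathbf a\wedge\mathbf b|_V\,|\mathbf c|_Q},
\]
which does not depend on the choices. If $V$ and $W$ are Hermitian and $K$ and $Q$ have the induced norms, then $\Xi$ is the product of the nonzero singular values of $\phi$. If $\phi$ comes from a map of lattices and $K$ and $Q$ have the induced lattices, then $\Xi$ is the order of the torsion in the cokernel.

By Serre duality there is an exact sequence
\begin{equation}\label{eq:total}
0\to S_1\xrightarrow{EG}S_{14}\to\CC^{2m}\oplus W_{13}\to M_1^\vee\to0.
\end{equation}
The middle map sends $F$ to $(\pi(F/EG),\ev(F/E))$, which records the principal parts of $f=F/EG$. The last map pairs such principal parts with $h\in M_1$ by summing the residues of $2\pi i\,fh\,d\tau$. The residues at the cusps are, up to sign, the constant terms of $fh$ and $f^*h^*$. The annihilator of $\CC^{2m}$ in $M_1$ is $\CC E$, and that of $W_{13}$ is zero. Taking the two summands in either order, we get four exact sequences:
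\begin{align}
&0\to S_1\xrightarrow{E}S_2\to\CC^{2m}\to(M_1/\CC E)^\vee\to0,\tag{A}\\
&0\to S_2\xrightarrow{G}S_{14}\to W_{13}\to(\CC E)^\vee\to0,\tag{B}\\
&0\to S_1\xrightarrow{G}S_{13}\to W_{13}\to M_1^\vee\to0,\tag{C}\\
&0\to S_{13}\xrightarrow{E}S_{14}\to\CC^{2m}\to0\to0.\tag{D}
\end{align}
Give $S_1$, $S_2$, $\CC^{2m}$ and the three dual spaces the volumes defined by the lattices above and their duals. Give $W_{13}$ its Hermitian volume, and give $S_{13}$ and $S_{14}$ the volumes of the norms
\[
\|F\|_\flat^2=\int_X\nu(F)\,Y^{-12}.
\]
Denote the four determinants by $\Xi_A$, $\Xi_B$, $\Xi_C$ and $\Xi_D$.

\begin{prop}\label{p:four}
One has $\log|\cT|=\log\Xi_C+\log\Xi_D-\log\Xi_B+O(N\log p)$.
\end{prop}
\begin{proof}
Compute the determinant of (\ref{eq:total}) with a basis adapted to the filtration $EGS_1\subset GS_2\subset S_{14}$. The middle map is block triangular, and the result is $\Xi_A\Xi_B$. With the filtration $EGS_1\subset ES_{13}\subset S_{14}$ the result is $\Xi_C\Xi_D$. Finally, $\Xi_A$ is $|\cT|$ divided by the index of the image of $\ZZ^{2m}$ in the dual of $M_1(\ZZ)/\ZZ E$. This is the index in Lemma \ref{l:lattices}(c).
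\end{proof}

\section{Varying the weight}\label{s:weight}
In this section we compute $\Xi_D$. The \emph{density} of a space of cusp forms is the function $B=\sum\nu(F_i)$, where $F_i$ runs over an orthonormal basis.

\begin{lem}\label{l:density}
Let $k\in[13,14]$ and $\alpha\in(0,1]$. Consider the cusp forms for $\Gamma$ of real weight $k$ with a unitary multiplier system. Suppose that at each cusp, of width $w$ say, their expansions are in the functions $e^{2\pi i(n+\alpha)\tau/w}$ with $n\geq0$. Then their density $B$ satisfies
\begin{align*}
\int_XB\log(2Y)&\ll p+|\log\alpha|,\\
\int_XBY&=\frac{k-1}{4\pi}\Bigl(\frac d\alpha+p\log p\Bigr)+O(p).
\end{align*}
\end{lem}
\begin{proof}
The reproducing kernel of the space is the sum over $\Gamma/\{\pm1\}$ of the translates of the kernel of $\HH$ \cite{Petersson}. In $B(\tau)$ the term of $\gamma$ has modulus
\[
\frac{k-1}{4\pi}\Bigl(\frac{4y\operatorname{Im}\gamma\tau}{|\tau-\overline{\gamma\tau}|^2}\Bigr)^{k/2}.
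\]
For $y\geq\sqrt3/2$, sum this over all $\gamma\in\PSL_2(\ZZ)$ that do not fix $\infty$. The sum over a coset of the translations is $\ll y^{1-k/2}(\operatorname{Im}\gamma\tau)^{k/2}$, and the total is $\ll y^{2-k}$. After conjugating $\Gamma$ in $\SL_2(\ZZ)$, we see that $B\ll1$ where $Y\leq1$, and that on each cylinder the terms outside the stabilizer of the cusp contribute $O(y^{2-k})$. The Lipschitz summation formula evaluates the remaining terms. So on the cylinder of width $w$,
\[
B=\frac1w\sum_{n\geq0}\frac{\lambda_n^{k-1}}{\Gamma(k-1)}\,y^ke^{-\lambda_ny}+O(y^{2-k}),\qquad\lambda_n=\frac{4\pi(n+\alpha)}w.
\]
The error term and the region $Y\leq1$ contribute $O(p)$ to both integrals. A term with $n\geq w$ contributes $O(e^{-\lambda_n/2})$ to both. A term with $n<w$ contributes $O(1+|\log\lambda_n|)$ to the first integral and $(k-1)/\lambda_n+O(1)$ to the second. Now
\[
\sum_{n<w}|\log\lambda_n|\ll w+|\log\alpha|,\qquad\sum_{n<w}\frac1{\lambda_n}=\frac w{4\pi}\Bigl(\frac1\alpha+\log w+O(1)\Bigr).
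\]
Adding the cases $w=1$ and $w=p$ proves the lemma.
\end{proof}

\begin{lem}\label{l:flat}
On $S_{13}$ and on $S_{14}$, the volumes of $\|\cdot\|$ and $\|\cdot\|_\flat$ differ by a factor $e^{O(p)}$.
\end{lem}
\begin{proof}
Choose a basis $F_i$ that is orthonormal for the first norm and orthogonal for the second. Then $\|F_i\|_\flat\ll1$. By Jensen's inequality $\sum\log\|F_i\|^2_\flat\geq-12\int_XB\log Y$, and Lemma \ref{l:density} applies with $\alpha=1$.
\end{proof}

Put $\kappa(\tau)=\log(y^{1/2}|\eta(\tau)|^2)$. This function is invariant under $\SL_2(\ZZ)$, and
\begin{equation}\label{eq:kappa}
\kappa=-\frac\pi6Y+O(\log2Y),\qquad\log\bigl(p^{1/2}\nu(E)\bigr)=\kappa(\tau)+\kappa(p\tau).
\end{equation}

\begin{prop}\label{p:D}
One has $\log\Xi_D=\frac{51}4\,m\log p+O(p)$.
\end{prop}
\begin{proof}
For $0\leq s\leq1$ let $H_s\subset S_{14}$ consist of the forms of order greater than $sm$ at both cusps, with the norm
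\[
\|F\|_s^2=\int_X\nu(F)\bigl(p^{1/2}\nu(E)\bigr)^{-s}.
\]
Thus $H_0=S_{14}$ and $H_1=ES_{13}$. Up to a scalar in the norm, division by $E^s$ identifies $H_s$ with a space as in Lemma \ref{l:density}, where
\[
k=14-s,\qquad\alpha=\lfloor sm\rfloor+1-sm.
\]
Let $B_s$ be its density.

By the surjectivity in (D), for $1\leq n\leq m$ there is $F_n\in S_{14}$ with $F_n=q^n+O(q^{n+1})$ and $F_n^*=O(q^{n+1})$. Fix a basis $\mathbf a$ of $S_{13}$. Then $E\mathbf a$, together with the $F_n$ and $F_n^*$ for $n>sm$, is a basis of $H_s$. Let $V(s)$ be its Gram determinant, and put $\widetilde V(s)=\alpha^{2k-2}V(s)$.

On each interval $(n-1)/m\leq s<n/m$ the basis is constant. The Fricke involution preserves $B_s$ and exchanges $\kappa(\tau)$ and $\kappa(p\tau)$. Hence (\ref{eq:kappa}) and Lemma \ref{l:density} give
\begin{align*}
\frac{V'(s)}{V(s)}&=-\int_XB_s\cdot\bigl(\kappa(\tau)+\kappa(p\tau)\bigr)=-2\int_XB_s\kappa\\
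&=2m(k-1)\Bigl(\frac1\alpha+\log p\Bigr)+O(p+|\log\alpha|).
\end{align*}
Since $\alpha'(s)=-m$, the factor $\alpha^{2k-2}$ removes the pole:
\begin{equation}\label{eq:derivative}
\frac{\widetilde V'(s)}{\widetilde V(s)}=2m(13-s)\log p+O(p+|\log\alpha|).
\end{equation}

Now let $s$ increase to $n/m$ with $p$ fixed, so that $\alpha\to0$. The leading term of the $q$-expansion gives
\[
\|F_n\|_s^2=\|F_n^*\|_s^2\sim p^{-s/2}\,\Gamma(k-1)\,(4\pi\alpha)^{1-k}.
\]
Every other entry of the Gram matrix has a finite limit, since its integrand decays exponentially at both cusps, uniformly in $s$. Therefore $V(s)\sim\|F_n\|_s^4\,V(n/m)$. At $s=n/m$ we have $\alpha=1$, so there $\log\widetilde V$ jumps by $\frac nm\log p+O(1)$.

Integrate (\ref{eq:derivative}), using $\int_0^1|\log\alpha|\,ds=1$, and add the $m$ jumps. The result is
\[
\log V(1)-\log V(0)=25m\log p+\tfrac12m\log p+O(p).
\]
The Gram determinant of $\mathbf a$ for $\|\cdot\|$ is $p^{(d-1)/2}V(1)$. Since $G^*=p^6G(p\tau)$, the images of the $F_n$ and $F_n^*$ in $\CC^{2m}$ form a triangular matrix with determinant $\pm p^{-6m}$. By Lemma \ref{l:flat},
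\[
\log\Xi_D=\tfrac12\bigl(\tfrac{51}2+12\bigr)m\log p-6m\log p+O(p),
\]
as claimed.
\end{proof}

\section{Exploiting the lowering operator}\label{s:lowering}
The operator $\sL=-2iy^2\,\partial/\partial\bar\tau$ lowers weights by two and commutes with multiplication by holomorphic forms. Its kernel on square integrable forms of weight $k\geq1$ is $S_k$. We use three standard facts; see Section 4 of \cite{DFI} for the spectral theory.
\begin{enumerate}
\item[(S1)] In weight one, $\sL^*\sL$ acts by $t^2$ on the part of the spectrum with eigenvalue $\frac14+t^2$. The spectrum consists of the Maass cusp forms and the Eisenstein series of the two cusps.
\item[(S2)] In weight two, $\sL^*\sL\geq3/16$ on the orthogonal complement of $S_2$. Indeed $\sL\sL^*$ is the Laplacian on functions, and Selberg's theorem \cite{Selberg} applies.
\item[(S3)] In weight $13$, $\sL^*\sL\geq11$ on the orthogonal complement of $S_{13}$, by the commutation relation $\sL\sL^*=\sL^*\sL+11$ in weight $11$.
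\end{enumerate}
We also use a local fact. On a disc of radius at most one with coordinate $\zeta$, the Cauchy transform writes a smooth function $v$ as
\begin{equation}\label{eq:cauchy}
v=v_0+v_1,\qquad v_0\text{ holomorphic},\qquad\int|v_1|^2\ll\int|\partial v/\partial\bar\zeta|^2,
\end{equation}
where the integrals are taken with respect to Lebesgue measure.

Fix $\tau_0$ with $j(\tau_0)=1$. Fix a closed disc $D$ about $\tau_0$ that lies in $\{Y<1\}$ and whose $\PSL_2(\ZZ)$-translates are disjoint. Let $\psi$ be a smooth function supported in the interior of $D$ and equal to one near $\tau_0$. Elements of $\SL_2(\ZZ)$ identify $D$ with a disc about each point of $Z$, and they identify forms on these discs with functions on $D$. For $F\in S_{k+12}$, where $k=1$ or $2$, define a smooth form $u_F$ of weight $k$ by
\[
u_F=\frac{F-F(\tau_0)\psi}G\ \text{ on each disc},\qquad u_F=\frac FG\ \text{ elsewhere}.
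\]

\begin{lem}\label{l:u}
One has $\|\sL u_F\|\ll\|\ev F\|$ and $\|F\|_\flat\asymp\|u_F\|+\|\ev F\|$. In particular $\|Gf\|_\flat\asymp\|f\|$ for $f\in S_k$.
\end{lem}
\begin{proof}
Outside the discs $u_F$ is holomorphic and $\nu(G)\asymp Y^{12}$. On a disc, $\sL u_F$ is $F(\tau_0)$ times a fixed smooth function. The identity $F=Gu_F+F(\tau_0)\psi$ bounds the norm of $F$ there. Conversely, $F\mapsto F(\tau_0)$ and $F\mapsto(F-F(\tau_0))/G$ are bounded maps on square integrable holomorphic functions on $D$, and $(1-\psi)/G$ is bounded. Sum the squares of these estimates over the discs.
\end{proof}

\begin{prop}\label{p:B}
One has $\log\Xi_B=12m\log p-\log\covol\Lambda+O(p)$, where the covolume is taken for the norm $\|\cdot\|$.
\end{prop}
\begin{proof}
Let $F\in S_{14}$, and let $f$ be the orthogonal projection of $u_F$ to $S_2$. By (S2) and Lemma \ref{l:u}, the form $u_{F-Gf}=u_F-f$ has norm $\ll\|\ev F\|$. Hence $\|F-Gf\|_\flat\ll\|\ev F\|$, and all nonzero singular values of $\ev\colon S_{14}\to W_{14}$ are $\asymp1$. The induced norm on the kernel is comparable with $\|\cdot\|$ on $S_2$. The sum of residues is a functional of norm $\asymp\sqrt d$ on $W_{14}$, since $y^7|G'|$ is constant on $Z$. Passing to the volumes used in (B), we obtain
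\[
\log\Xi_B=-\log\covol\Lambda-\frac12\sum_{z\in Z}\log\nu(E)(z)+O(p).
\]
Modulo $\SL_2(\ZZ)$, the points $pz$ for $z\in Z$ are $p\tau_0$ and the $(\tau_0+b)/p$ with $0\leq b<p$. The product of $|\eta|$ over these points is $|\eta(\tau_0)|^d$, and the product of their imaginary parts is $p^{1-p}(\operatorname{Im}\tau_0)^d$. By (\ref{eq:kappa}),
\[
\sum_{z\in Z}\log\nu(E)(z)=2d\,\kappa(\tau_0)-p\log p=-24m\log p+O(p).\qedhere
\]
\end{proof}

In weight one there is no spectral gap. Let $0\leq\sigma_1\leq\cdots\leq\sigma_{d-1}\ll1$ be the singular values of $\ev\colon S_{13}\to W_{13}$, for the norm $\|\cdot\|_\flat$. Exactly $N$ of them vanish, and the same is true of the $t_j$.

\begin{lem}\label{l:few}
For $1/p\leq\delta\leq1/2$, the number of $j$ with $\sigma_j\leq\delta$ is $O(p/\log(1/\delta))$. In particular $N\ll p/\log p$.
\end{lem}
\begin{proof}
Let $U$ be the span of the corresponding singular vectors. Then $\dim U=\int_X\beta$, where $\beta(\tau)$ is the largest value of $\nu(F)Y^{-12}$ at $\tau$ for $F\in U$ with $\|F\|_\flat=1$. Put $R=\frac1{20}\log(1/\delta)$. We may assume that $R$ is large, and we divide $X$ into three parts.

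First suppose that $Y>R$. On a cylinder the norm $\|\cdot\|_\flat$ is given by the measure $dx\,dy/y$, and the functions $e^{2\pi in\tau/w}$ with $n\geq1$ are orthogonal. The $n$th has at most a proportion $e^{-4\pi n(R-1)/w}$ of its mass in $y>R$. Summing over $n$ and $w$, this part contributes $O(p/R)$.

Next suppose that $Y\leq R$ and that the ball of radius $R$ about $\tau$ does not embed in $X$. Write $\tau=\gamma\tau'$ with $\tau'$ in the standard fundamental domain of $\SL_2(\ZZ)$. Then the coset $\Gamma\gamma$ is fixed by a matrix other than $\pm1$ that moves $\tau'$ by at most $2R$. Its entries are at most $e^{2R}<p$. There are $O(e^{8R})$ such matrices. None is scalar modulo $p$, so each fixes at most two points of $\Gamma\backslash\SL_2(\ZZ)=\mathbf P^1(\FF_p)$. Thus this part has area $O(e^{8R})$. The unit ball about $\tau$ covers each point of $X$ at most $O(R)$ times, so $\beta\ll R$ by the mean value inequality. The contribution is $O(p^{1/2})$.

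Finally suppose that the ball $B_R$ of radius $R$ about $\tau$ embeds. Let $F\in U$ with $\|F\|_\flat=1$, so that $\|u_F\|\ll1$ and $\|\sL u_F\|\ll\delta$. In the disc model centred at $\tau$, the form $u_F$ becomes a function $v$. Up to constants, the squared norms of $u_F$ and $\sL u_F$ on $B_R$ are the Lebesgue integrals of
\[
|v|^2(1-|\zeta|^2)^{-1}\quad\text{and}\quad|\partial v/\partial\bar\zeta|^2(1-|\zeta|^2).
\]
On $B_R$ we have $1-|\zeta|^2\gg e^{-R}$. By (\ref{eq:cauchy}), $u_F$ differs there from a holomorphic form by a form of norm $O(e^R\delta)$. The monomials $\zeta^n$ are orthogonal on every ball about the centre. The ratio of the mass of $\zeta^n$ on $B_1$ to its mass on $B_R$ is largest for $n=0$, and then it is $O(1/R)$. Hence
\[
\int_{B_1}\nu(u_F)\ll\frac1R+e^{2R}\delta^2\ll\frac1R.
\]
As $\|\ev F\|\leq\delta$, the same bound holds for $\int_{B_1}\nu(F)Y^{-12}$. The mean value inequality gives $\beta(\tau)\ll1/R$, so this part contributes $O(p/R)$ as well.
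\end{proof}

\begin{lem}\label{l:compare}
There is an absolute constant $A\geq9$ such that the following hold:
\begin{enumerate}
\item[(a)] if $t_j\leq p^{-8}$, then $j\leq d-1$ and $\sigma_j\ll p^7t_j$,
\item[(b)] if $\sigma_j\leq p^{-A}$, then $t_j\ll\sigma_j$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a) it is enough to treat $j\leq d$, as the argument will exclude $j=d$. Let $\phi_1,\ldots,\phi_j$ be the first $j$ Maass forms, chosen orthonormal. Each $\sL\phi_i$ is a cusp form of weight $-1$ and norm $t_i$. Its Fourier expansions involve the Whittaker functions $W_{\pm1/2,\,\sqrt{-1}\,t_i}(4\pi|n|y/w)$ with $n\neq0$. For large arguments $r$ these are $\asymp r^{\pm1/2}e^{-r/2}$, uniformly in $t_i\leq1$. Applying this to each Fourier mode in the region $y\gg w$, we get $\|G\sL\phi_i\|\ll\|Y^6\sL\phi_i\|\ll p^6t_i$. So if $\phi$ is a unit vector in the span of the $\phi_i$, then $\|\sL(G\phi)\|\ll p^7t_j$.

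Let $F$ be the orthogonal projection of $G\phi$ to $S_{13}$ for the norm $\|\cdot\|$. By (S3),
\[
\|F-G\phi\|\ll p^7t_j.
\]
On each disc about a point of $Z$, write $\phi=v_0+v_1$ as in (\ref{eq:cauchy}). The holomorphic function $F-Gv_0$ takes the value $F(\tau_0)$ at the centre, and the norm of $v_0$ on the disc is bounded by a constant times that of $Gv_0$. Summing over the discs, and using $\nu(G)\asymp Y^{12}$ outside them, we find
\begin{align*}
\|\ev F\|&\ll\|F-G\phi\|+\|\sL\phi\|\ll p^7t_j,\\
1=\|\phi\|&\ll\|G\phi\|_\flat+\|\sL\phi\|\ll\|F\|_\flat+p^7t_j.
\end{align*}
Thus $\|F\|_\flat\gg1$. The linear map $\phi\mapsto F$ is therefore injective, and (a) follows from the min-max principle.

For (b) we need a bound for the Eisenstein series $\cE_t$ of either cusp, with parameter $\frac12+it$. The Fourier expansions of $L(1+2it,\varepsilon)\cE_t$ at the two cusps (Section 7.2 of \cite{Miyake}) have divisor sums as their nonconstant coefficients, up to factors $p^{O(1)}$. Their constant terms involve $L(1+2it,\varepsilon)$ and $L(2it,\varepsilon)$, with gamma factors that are regular at $t=0$. Moreover $|L(1+2it,\varepsilon)|\gg p^{-1/2}$ for $|t|\leq1/p$, by the class number formula and the bound $L'(1+2it,\varepsilon)\ll\log^2p$. Hence
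\[
\nu(\cE_t)\leq p^{O(1)}Y\qquad(|t|\leq1/p).
\]

Let $F$ lie in the span of the first $j$ singular vectors, with $\|F\|_\flat=1$, and put $u=u_F$. By Lemma \ref{l:u}, $\|u\|\asymp1$ and $\|\sL u\|\ll\sigma_j$. On the cylinders $u$ is holomorphic and vanishes at the cusps, so $\|Y^{1/2}u\|\ll p^{1/2}$. By Cauchy--Schwarz there is an absolute $A_0>0$ with $|\langle u,\cE_t\rangle|^2\leq p^{A_0}$ for $|t|\leq1/p$. Write $u=u_c+u_e$ for the cuspidal and Eisenstein parts. Split the spectral integral at $|t|=\delta$, where $\delta=p^{-A_0-1}$. By (S1),
\[
\|u_e\|^2\ll p^{A_0}\delta+\delta^{-2}\sigma_j^2\ll1/p,
\]
provided that $A\geq A_0+2$. So $\|u_c\|\gg1$, while $\|\sL u_c\|\leq\|\sL u\|\ll\sigma_j$. The map $F\mapsto u_c$ is injective, and the min-max principle proves (b).
\end{proof}

\begin{prop}\label{p:C}
One has $\log\Xi_C=-\mu_\infty+O(p\sqrt{\log p})$. The sum defining $\mu_\infty$ has $O(p/\log p)$ terms.
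\end{prop}
\begin{proof}
In (C), the norm induced on $S_1$ is comparable with $\|\cdot\|$, by Lemma \ref{l:u}. The quotient norm on $M_1^\vee$ is dual to a constant multiple of $\|\ev h\|$. So Lemmas \ref{l:lattices} and \ref{l:few} give
\[
\log\Xi_C=\sum_{j>N}\log\sigma_j+O(p).
\]
Let $J$ be the set of $j>N$ with $\sigma_j\leq p^{-A}$. By Lemma \ref{l:few} we have $|J|\ll p/\log p$, and the terms outside $J$ contribute
\[
\ll p+\int_1^{A\log p}\#\{j:\sigma_j\leq e^{-r}\}\,dr\ll p\log\log p.
\]
By Lemma \ref{l:compare}, $\log\sigma_j=\log t_j+O(\log p)$ for $j\in J$, and $J$ contains every $j$ with $0<t_j<\delta_p$. Each of the other members of $J$ has $|\log t_j|\leq(\log p)^{3/2}$. The proposition follows.
\end{proof}

\section{The growth of torsion}\label{s:growth}
The lattice $\Lambda=H^0(\cX,\Omega)$ is the lattice of N\'eron differentials of the semistable abelian variety $J_0(p)$. Its Faltings height is therefore
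\[
h(J_0(p))=-\log\covol\Lambda+O(p),
\]
where the error accounts for the choice of normalization. Jorgenson and Kramer (Section 6 of \cite{JK}), building on \cite{AU} and \cite{MU}, proved that
\begin{equation}\label{eq:JK}
h(J_0(n))=\tfrac13\,g\log n+o(g\log n)
\end{equation}
for squarefree $n$ prime to $6$, where $g$ is the genus of $X_0(n)$.

\begin{thm}\label{t:main}
As $p\to\infty$ through the primes congruent to $23$ modulo $24$,
\[
\log|\cT|+\mu_\infty=\frac{p\log p}{32}-h(J_0(p))+O\bigl(p\sqrt{\log p}\bigr)=\Bigl(\frac1{288}+o(1)\Bigr)p\log p.
\]
\end{thm}
\begin{proof}
Insert Propositions \ref{p:D}, \ref{p:B} and \ref{p:C} into Proposition \ref{p:four}, and recall that $N\log p\ll p$. Since $(\frac{51}4-12)m=(p+1)/32$, this gives the first equality. The second follows from (\ref{eq:JK}) with $g=(p+1)/12$, because $\frac1{32}-\frac1{36}=\frac1{288}$.
\end{proof}

\begin{rmk}
There is an independent check on the constant $1/32$. Up to the cusps, $\cL$ is a square root of the canonical bundle. The Riemann--Roch formula of \cite{Faltings} thus suggests the main term $\frac18\omega^2-h(J_0(p))$, where $\omega^2$ is the Arakelov self-intersection of the canonical bundle. By \cite{AU} and \cite{MU} one has $\omega^2\sim3g\log p$, and $\frac38g\sim p/32$.
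\end{rmk}

For a prime $\ell\geq7$ different from $p$, let $n_\ell$ be the number of isomorphism classes of continuous irreducible representations $\Gal(\overline\QQ/\QQ)\to\GL_2(\overline\FF_\ell)$ that are unramified outside $p$, have conductor $p$ and determinant $\varepsilon$, and have image of order divisible by $\ell$. By Dickson's classification, each such image contains a conjugate of $\SL_2(\FF_\ell)$.

\begin{cor}\label{c:galois}
For $p\equiv23\pmod{24}$,
\[
\sum_\ell n_\ell\log\ell\leq\sum_{\ell\nmid6p}\bigl(\dim S_1(\FF_\ell)-N\bigr)\log\ell\leq\log|\cT|\leq\Bigl(\frac1{288}+o(1)\Bigr)p\log p.
\]
\end{cor}
\begin{proof}
The last inequality holds because $\mu_\infty\geq0$, and the middle one follows from Proposition \ref{p:katz}. A representation counted by $n_\ell$ is odd, so it is modular \cite{KW}. Being unramified at $\ell$, it comes from an eigenform in $S_1(\FF_\ell)\otimes\overline\FF_\ell$ \cite{Gross}, \cite{CoV}, \cite{Ed1}. The reduction of $S_1(\ZZ)$ spans a Hecke stable subspace of dimension $N$, whose systems of eigenvalues come from finite subgroups of $\GL_2(\CC)$ \cite{DS}. For $\ell\geq7$ these groups do not have $\PSL_2(\FF_\ell)$ as a subquotient. So the $n_\ell$ eigenforms are linearly independent modulo that subspace.
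\end{proof}

\begin{cor}\label{c:dichotomy}
Let $p\equiv23\pmod{24}$.
\begin{enumerate}
\item[(a)] Every nonzero $t_j$ is at least $p^{-(1/288+o(1))p}$.
\item[(b)] For each $c<1/288$ there is $c'>0$ such that, for all large $p$, either $|\cT|\geq p^{cp}$ or else $0<t_j<\exp(-c'\log^2p)$ for some $j$.
\item[(c)] Along any sequence of primes for which the least nonzero $t_j$ is at least $\exp(-o(\log^2p))$, one has $\log|\cT|\sim\frac1{288}\,p\log p$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) follows from Theorem \ref{t:main} because $|\cT|\geq1$. If $t$ is the least nonzero $t_j$, then Proposition \ref{p:C} shows that
\[
\mu_\infty\ll\frac p{\log p}\,\max\bigl(0,\log(1/t)\bigr).
\]
Together with Theorem \ref{t:main}, this proves (b) and (c).
\end{proof}

\begin{rmk}
If the nonzero $t_j$ near the origin behaved like random points with density of order $p$, then the sum (\ref{eq:mu}) would be nonempty with probability $O(p\,\delta_p)$, which is summable over $p$. This is only a heuristic, and the hypothesis in Corollary \ref{c:dichotomy}(c) remains open. Theorem \ref{t:main} also leaves open how the order of $\cT$ is distributed among the primes $\ell$, including $\ell=2$, $3$ and $p$.
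\end{rmk}

\end{document}
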